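\documentclass[leqno,11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\m}{\mathfrak m}
\newcommand{\e}{\varepsilon}
\newcommand{\vrho}{\varrho}
\newcommand{\vphi}{\varphi}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\title[Dimension-free gradient estimates with log-concave weights]{Dimension-free Calder\'on--Zygmund estimates for $p$-Laplace type equations and convex functionals with log-concave weights}
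\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35B65, 35J25, 35J70, 35J92, 49N60}
\keywords{Nonlinear Calder\'on--Zygmund theory, dimension-free estimates, Neumann problems, convex domains, log-concave weights, nonstandard growth}

\begin{document}

\begin{abstract}
We prove global Calder\'on--Zygmund gradient estimates for the $p$-Laplace equation with Neumann condition, for every log-concave weight on every convex domain. The constant depends only on $p$ and on the integrability exponent. The proof uses no ellipticity, and it applies to all even convex integrands with lower and upper growth exponents $1<p\le q<\infty$, with no restriction on $q/p$. For bounded local minimizers we obtain estimates up to the boundary, and Lipschitz regularity for a class of integrands which contains all sums of powers of seminorms.
\end{abstract}

\maketitle

\section{Introduction}

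The subject of this paper is the integrability of the gradient of solutions to
\begin{equation}\label{eq}
\diver\big(\vrho\,|\nabla u|^{p-2}\nabla u\big)=\diver(\vrho\,F)\quad\text{in }\Omega,
\end{equation}
with the natural (Neumann) boundary condition. Throughout, $p>1$, $\Omega\subset\R^n$ is a convex open set, possibly unbounded, and $\vrho=e^{-h}$ with $h:\Omega\to\R$ convex. The weight may vanish at the boundary at any rate. We write $d\m=\vrho\,dx$, and $\A(\nabla u)=|\nabla u|^{p-2}\nabla u$ for the stress field.

For $\Omega=\R^n$ and $\vrho\equiv1$, the basic theorem of nonlinear Calder\'on--Zygmund theory is the estimate
\begin{equation}\label{iw}
\|\A(\nabla u)\|_{L^\gamma}\le C(n,p,\gamma)\,\|F\|_{L^\gamma},\qquad p'\le\gamma<\infty,
\end{equation}
of Iwaniec \cite{Iw}; see also \cite{DM,CP}. Its proofs compare $u$ with $p$-harmonic functions on balls and conclude by a covering argument. This scheme extends to convex domains, where boundary Lipschitz estimates are available \cite{BL,CM1,GS}, and to weights whose logarithm is small in BMO \cite{BDGP}. It needs a doubling measure and a regularity theory for the homogeneous equation, and its constants depend on $n$.

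Log-concave weights are in general not doubling, and they need not support a Sobolev inequality. Nevertheless, Antonini, Ciraolo and Pagliarin \cite{ACP} proved that the second order estimate $\A(\nabla u)\in W^{1,2}$ of Cianchi and Maz'ya \cite{CM2} holds for all of them. Higher integrability of $\nabla u$ does not follow from this, and its absence is felt in \cite{ACP}: for $p>2$ the local estimates there are confined to powers of concave functions, because $\|\A(\nabla u)\|_{L^2(\m)}$ is not controlled by the energy.

In the linear case much more is known. Riesz transforms are bounded on $L^\gamma$ with a constant depending only on $\gamma$, by theorems of Stein \cite{St2} for Lebesgue measure, of Meyer \cite{Me} for Gaussian measure, and of Bakry \cite{Ba} for smooth log-concave measures. Our first result is the nonlinear counterpart of these theorems.

We say that $u\in W^{1,1}_{loc}(\Omega)$, with $\nabla u\in L^p(\m)$, is a weak solution to the Neumann problem for \eqref{eq} if
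\begin{equation}\label{weak}
\int_\Omega \A(\nabla u)\cdot\nabla\vphi\,d\m=\int_\Omega F\cdot\nabla\vphi\,d\m
\end{equation}
for all $\vphi\in W^{1,1}_{loc}(\Omega)$ with $\nabla\vphi\in L^p(\m)$.

\begin{theorem}\label{thm:p}
Let $p>1$ and $p'\le\gamma<\infty$. There is a constant $C=C(p,\gamma)$, independent of $n$, $\Omega$ and $\vrho$, such that every weak solution to \eqref{weak} with $F\in L^{p'}(\m)\cap L^\gamma(\m)$ satisfies
\[
\int_\Omega|\A(\nabla u)|^\gamma\,\vrho\,dx\le C\int_\Omega|F|^\gamma\,\vrho\,dx .
\]
\end{theorem}

In particular, the constant in \eqref{iw} can be taken independent of $n$. For $p\ne2$ we have not found this in the literature, nor the qualitative implication $F\in L^\gamma(\m)\Rightarrow\A(\nabla u)\in L^\gamma(\m)$ for general log-concave weights. For the problem studied in \cite{ACP} we obtain the following consequence, where $d_\Omega$ is the diameter of $\Omega$.

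\begin{corollary}\label{cor}
Let $\Omega$ be bounded, $p'\le\gamma<\infty$, and let $f\in L^\gamma(\m)$ have zero mean. If $u\in W^{1,p}(\Omega;\vrho)$ is a weak solution to $-\diver(\vrho\,\A(\nabla u))=\vrho f$ with homogeneous Neumann condition, then
\[
\|\A(\nabla u)\|_{L^\gamma(\m)}\le C(p,\gamma)\,d_\Omega\,\|f\|_{L^\gamma(\m)}.
\]
\end{corollary}

Our proof does not use the regularity of $p$-harmonic functions, and so it applies to problems for which no regularity theory is available. Let $\Phi:\R^n\to[0,\infty)$ be convex, even and positive away from the origin, and assume that for some $1<p\le q<\infty$
\begin{equation}\label{pq}
t^p\,\Phi(\xi)\le\Phi(t\xi)\le t^q\,\Phi(\xi)\qquad\text{for all }t\ge1,\ \xi\in\R^n .
\end{equation}
Neither differentiability nor strict convexity is required. Let $\kappa\geq 1$ be such that for each $\lambda>0$ there is a positive definite symmetric matrix $T_\lambda$ with
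\begin{equation}\label{john}
T_\lambda\overline B_1\subset\{\Phi\le\lambda\}\subset\kappa\,T_\lambda\overline B_1 .
\end{equation}
By John's theorem one can always take $\kappa=\sqrt n$, and $\kappa=1$ works if $\Phi$ is radial. We denote by $\Phi^*$ the Legendre transform of $\Phi$, and we set
\[
\E(\Omega)=\Big\{v\in W^{1,1}_{loc}(\Omega):\int_\Omega\Phi(\nabla v)\,d\m<\infty\Big\},\qquad
\mathcal F(v;\Omega)=\int_\Omega\big(\Phi(\nabla v)-F\cdot\nabla v\big)\,d\m .
\]

\begin{theorem}\label{thm:global}
Let $\Phi$ be as above, let $\Phi^*(F)\in L^1(\m)$, and let $u$ minimize $\mathcal F(\,\cdot\,;\Omega)$ in $\E(\Omega)$. Then for every $s\ge1$
\[
\int_\Omega\Phi(\nabla u)^s\,\vrho\,dx\le C\int_\Omega\Phi^*(F)^s\,\vrho\,dx,\qquad C=C(p,q,s,\kappa).
\]
\end{theorem}

This includes, for instance, the equation $\sum_i\partial_i(|\partial_iu|^{p_i-2}\partial_iu)=\diver F$ with arbitrary exponents $p_i>1$.

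Our next results are local. Let $B_r$ denote balls with a fixed center in $\overline\Omega$, and put $\Omega_r=\Omega\cap B_r$. We call $u\in\E(\Omega_R)$ a \emph{local minimizer in $\Omega_R$} if $\mathcal F(u;\Omega_R)\le\mathcal F(u+\vphi;\Omega_R)$ for every bounded $\vphi\in\E(\Omega_R)$ which vanishes outside a compact subset of $B_R$. Thus $\vphi$ is free on $\partial\Omega$. We set $\overline\Phi(t)=\max_{|\xi|\le t}\Phi(\xi)$.

\begin{theorem}\label{thm:local}
Let $\Phi$ be as above, let $\Phi^*(F)\in L^s(\Omega_R;\m)$ with $s>1$, and let $u$ be a bounded local minimizer in $\Omega_R$. Then for $0<r<R$
\[
\int_{\Omega_r}\Phi(\nabla u)^s\,d\m\le C\int_{\Omega_R}\Phi^*(F)^s\,d\m+C\,\m(\Omega_R)\,\overline\Phi\Big(\frac{\osc_{\Omega_R}u}{R-r}\Big)^s,
\]
where $C=C(p,q,s,\kappa)$.
\end{theorem}

To reach $s=\infty$ we assume that, for some $c_\vrho>0$ and $a\ge0$,
\begin{equation}\label{mcp}
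\vrho\big(x+t(z-x)\big)\ge c_\vrho\,t^a\vrho(z)\qquad\text{for all }x,z\in\Omega_R,\ 0<t\le1 .
\end{equation}
This holds for every log-concave weight if $B_R\Subset\Omega$. It holds up to the boundary if $\vrho=g^a$ with $g$ concave, which is the class considered in \cite[Theorem 1.3]{ACP}.

\begin{theorem}\label{thm:lip}
Let $\Phi$ be as above, and assume in addition that $\Phi^{1/p}$ is convex and that \eqref{mcp} holds. Let $f\in L^\infty(\Omega_R)$, and let $u$ be a bounded local minimizer in $\Omega_R$ of $\int(\Phi(\nabla v)-fv)\,d\m$. Then $u$ is Lipschitz continuous in $\Omega_r$ for every $r<R$.
\end{theorem}

As far as we know, Theorems \ref{thm:global}--\ref{thm:lip} are new even for $\vrho\equiv1$ and away from the boundary. Gradient bounds are usually proved under some uniform convexity, at least for large $|\xi|$ \cite{FFM}. Under $(p,q)$-growth one also bounds $q/p$ \cite{Ma,BS}, or $q-p$ when the minimizer is bounded \cite{Ch,CKP}. The results closest to Theorem \ref{thm:lip} concern orthotropic integrands modelled on $\sum_i|\xi_i|^{p_i}$. For these, Lipschitz estimates for bounded solutions without a gap condition were obtained by differentiating the equation \cite{Li2,BBLV,BB,BBL}. Theorem \ref{thm:lip} covers every sum of powers of seminorms, crystalline ones included; see Example \ref{ex:sum}.

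The proofs rest on one construction. For each level $\lambda$ we take the largest and the smallest Lipschitz extension of $u$ from a good set, and we minimize the energy between these two obstacles. By the weighted Reilly identity, the minimizer $v$ satisfies the same gradient bound as the obstacles. If $u$ lay between the obstacles, comparing $u$ and $v$ with their average would bound the energy of $u$ above the level $\lambda$ by the datum alone. An asymmetric Lusin--Lipschitz inequality shows that $u$ leaves this region only on a set small enough to be absorbed.

Lipschitz truncation goes back to Acerbi and Fusco \cite{AF}, and gradient bounds for obstacle problems are classical in the unweighted case, see e.g. \cite{BrS}. Our Lusin--Lipschitz inequality is a variant of the one of Ambrosio, Bru\`e and Trevisan \cite{ABT} and is proved by their semigroup argument; this is where Bakry's theorem enters. A single global comparison function for each level, defined by a different variational problem, is also used by De Filippis, Kuusi and Mingione \cite{DKM} for second order estimates.

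The paper is structured as follows. Section \ref{sec:prelim} collects facts on the integrand and on diffusion semigroups. Section \ref{sec:lusin} contains the Lusin--Lipschitz inequality, and Section \ref{sec:obst} deals with the obstacle problem. Theorems \ref{thm:p}, \ref{thm:global} and \ref{thm:local} are proved in Section \ref{sec:proof}, and Theorem \ref{thm:lip} in Section \ref{sec:lip}. Section \ref{sec:rem} discusses the assumptions.

\section{Preliminaries}\label{sec:prelim}

We denote by $\eta_\e$ a standard even mollifier supported in $B_\e$. Since $h$ is locally Lipschitz, $\vrho$ is bounded away from $0$ and $\infty$ on compact subsets of $\Omega$. Since $h$ has an affine minorant, bounded subsets of $\Omega$ have finite $\m$-measure. Our assumptions on $(\Omega,\vrho)$ are preserved by linear changes of variables and by restriction to convex open subsets.

\subsection{The integrand}

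\begin{example}\label{ex:sum}
Let $H_1,\dots,H_k$ be seminorms whose sum is a norm, and let $p_i>1$. Then $\Phi=\sum_iH_i^{p_i}$ satisfies \eqref{pq} with $p=\min p_i$ and $q=\max p_i$. Moreover $\Phi^{1/p}$ is convex, being the $\ell^p$-norm of the nonnegative convex functions $H_i^{p_i/p}$.
\end{example}

\begin{example}
Let $\Phi$ be even and convex, with $|\xi|^{\ell}\le\Phi(\xi)\le A|\xi|^{\ell}$ for some $\ell>1$. For $\phi(t)=\Phi(t\xi)$ and $0<\theta<1$, convexity gives
\[
\frac{1-A\theta^\ell}{1-\theta}\,\phi(t)\le t\phi'(t)\le2^\ell A\,\phi(t).
\]
Taking $\theta$ small, we see that \eqref{pq} and \eqref{john} hold with $p,q,\kappa$ depending only on $\ell$ and $A$.
\end{example}

We shall measure convexity by the nonnegative quantity
\[
\mathcal D(\xi,\xi')=\Phi(\xi)+\Phi(\xi')-2\,\Phi\Big(\frac{\xi+\xi'}2\Big).
\]

\begin{lemma}\label{lem:phi}
There are constants $c_0>0$ and $K\ge1$ depending on $p,q$, and for each $\delta>0$ a constant $C_\delta$ depending on $p,q,\delta$, such that
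\begin{gather}
\Phi(\xi+\xi')\le(1+\delta)\Phi(\xi)+C_\delta\Phi(\xi'),\qquad |F\cdot\xi|\le\delta\,\Phi(\xi)+C_\delta\Phi^*(F),\label{young}\\
\mathcal D(\xi,\xi')\ge c_0\,\Phi(\xi)\quad\text{if }\ \Phi(\xi)\ge K\Phi(\xi'),\label{gap}\\
|T_\lambda^{-1}\xi|\le\kappa\max\big\{(\Phi(\xi)/\lambda)^{1/p},\,(\Phi(\xi)/\lambda)^{1/q}\big\}.\label{norm}
\end{gather}
\end{lemma}

\begin{proof}
For $0<t<1$, convexity and \eqref{pq} give $\Phi(\xi+\xi')\le(1-t)^{1-q}\Phi(\xi)+t^{1-q}\Phi(\xi')$. Young's inequality for $F$ and $\pm t\xi$ gives $|F\cdot\xi|\le t^{p-1}\Phi(\xi)+t^{-1}\Phi^*(F)$. This proves \eqref{young}. Next,
\[
2\,\Phi\Big(\frac{\xi+\xi'}2\Big)\le2^{1-p}(1+\delta)\Phi(\xi)+C_\delta\Phi(\xi'),
\]
and \eqref{gap} follows by taking $\delta$ small and then $K$ large. Finally, if $\xi\ne0$ and $t$ is the maximum in \eqref{norm}, then $\Phi(\xi/t)\le\lambda$ by \eqref{pq}, and \eqref{john} applies.
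\end{proof}

\subsection{Diffusion semigroups}\label{sec:semi}
Suppose that $\Omega=\R^n$ and that $h$ is smooth and convex, with $\m(\R^n)<\infty$. Let $L=\Delta-\nabla h\cdot\nabla$, and let $P_t=e^{tL}$ be the associated symmetric Markov semigroup on $L^2(\m)$. We use four classical facts, in which $1<\alpha,\gamma<\infty$ and $C_\gamma$ depends only on $\gamma$.
\begin{enumerate}
\item[(P1)] $|\nabla P_tu|\le P_t|\nabla u|$ for $u\in C^\infty_c(\R^n)$; see \cite[Chapter 3]{BGL}.
\item[(P2)] Wang's Harnack inequality \cite{Wa}, \cite[Section 5.6]{BGL}: for $\phi\ge0$,
\[
P_t\phi(z)\le\big(P_t(\phi^\alpha)(y)\big)^{1/\alpha}\exp\Big(\frac{|z-y|^2}{4(\alpha-1)t}\Big).
\]
\item[(P3)] Stein's maximal inequality \cite{St1}: the function $P^*\phi=\sup_{t>0}|P_t\phi|$ satisfies $\|P^*\phi\|_{L^\gamma(\m)}\le C_\gamma\|\phi\|_{L^\gamma(\m)}$.
\item[(P4)] Bakry's theorem \cite{Ba}, see also \cite{CD}: the Riesz transform $\mathcal R=\nabla(-L)^{-1/2}$, set equal to zero on constants, is bounded on $L^\gamma(\m)$ with norm at most $C_\gamma$.
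\end{enumerate}
By duality, the adjoint $\mathcal R^*$ maps vector fields in $L^\gamma(\m)$ to functions in $L^\gamma(\m)$, with norm at most $C_{\gamma'}$. Also, $\mathcal R^*\nabla u=\sqrt{-L}\,u$ for $u\in C_c^\infty(\R^n)$.

\section{An asymmetric Lusin--Lipschitz inequality}\label{sec:lusin}

The point of the next lemma is that the coefficient of $g(x)$ is arbitrarily small, while $g$ does not depend on $\e$.

\begin{lemma}\label{lem:lusin}
Let $1<\gamma_1\le\gamma_2<\infty$, and let $u\in W^{1,1}_{loc}(\Omega)$ satisfy $\nabla u=X_1+X_2$ with $X_i\in L^{\gamma_i}(\m)$. Then there are functions $g_1,g_2:\Omega\to[0,\infty]$ with
\begin{equation}\label{gbound}
\|g_i\|_{L^{\gamma_i}(\m)}\le C(\gamma_1,\gamma_2)\,\|X_i\|_{L^{\gamma_i}(\m)},\qquad i=1,2,
\end{equation}
such that $g=g_1+g_2$ and the precise representative of $u$ satisfy
\begin{equation}\label{lusin}
|u(x)-u(y)|\le|x-y|\,\big(\e\,g(x)+A_\e\,g(y)\big)
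\end{equation}
for all distinct $x,y\in\Omega$ and all $0<\e<1$. The constant $A_\e\ge1$ depends only on $\e$ and $\gamma_1$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We first work in the setting of Section \ref{sec:semi}, with $u,X_1,X_2$ smooth and compactly supported. Let $\alpha=(1+\gamma_1)/2$ and
\[
g_i=P^*(\mathcal R^*X_i)+\big(P^*(|X_i|^\alpha)\big)^{1/\alpha}.
\]
Then \eqref{gbound} follows from (P3) and (P4). The kernel
\[
k_t(\tau)=\pi^{-1/2}\big(\tau^{-1/2}-(\tau-t)^{-1/2}\chi_{\{\tau>t\}}\big)
\]
satisfies $\int_0^\infty|k_t|\,d\tau=4\sqrt{t/\pi}$ and $\int_0^\infty k_t(\tau)\sqrt\mu\,e^{-\tau\mu}\,d\tau=1-e^{-t\mu}$ for $\mu\ge0$. By the spectral theorem, $u-P_tu=\int_0^\infty k_t(\tau)P_\tau\sqrt{-L}\,u\,d\tau$. Hence, outside a null set,
\begin{equation}\label{small}
|u-P_tu|\le3\sqrt t\,g\qquad\text{for all }t>0.
\end{equation}
Given $x\ne y$, choose $t$ with $3\sqrt t=\e|x-y|$. For $z$ on the segment $[x,y]$, (P1) and (P2) give
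\[
|\nabla P_tu(z)|\le P_t|X_1|(z)+P_t|X_2|(z)\le\exp\Big(\frac{9}{4(\alpha-1)\e^2}\Big)\,g(y).
\]
Together with \eqref{small} at $x$ and at $y$, this proves \eqref{lusin} for a.e. $(x,y)$, with $A_\e=1+\exp\big(9/(4(\alpha-1)\e^2)\big)$.

\emph{Step 2.} We turn to the general case. The validity of \eqref{lusin} for a.e. $(x,y)$ is preserved when $u$ converges in $L^1_{loc}$ and $g$ converges weakly in $L^1_{loc}$, as one sees by integrating against nonnegative test functions of $(x,y)$. We use this three times, extracting weak limits of $g_1,g_2$ by means of \eqref{gbound}.

Let $\Omega'\Subset\Omega$ be convex and open, and assume that $u,X_1,X_2$ are smooth near $\overline{\Omega'}$. Take a cut-off function $\chi$ equal to $1$ near $\overline{\Omega'}$, and replace $u,X_1,X_2$ by $\chi u$, $\chi X_1+u\nabla\chi$, $\chi X_2$. Let $H$ be a convex Lipschitz extension of $h|_{\Omega'}$ to $\R^n$, and set
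\[
h_j=\big(H+j\dist(\cdot,\Omega')\big)*\eta_{j^{-2}} .
\]
These functions are smooth and convex, and $e^{-h_j}$ is integrable for large $j$. The weights $e^{-h_j}$ are locally uniformly bounded. They converge to $\vrho$ uniformly in $\Omega'$, and to zero outside $\overline{\Omega'}$. Applying Step 1 to $h_j$ and letting $j\to\infty$, we get \eqref{gbound}, and \eqref{lusin} almost everywhere, with $\Omega'$ in place of $\Omega$. Next we remove the smoothness assumption by mollifying $u,X_1,X_2$. Finally we let $\Omega'$ exhaust $\Omega$.

Averaging \eqref{lusin} over $B_r(x)\times B_r(y)$ and letting $r\to0$, we see that it holds whenever $x$ and $y$ are Lebesgue points of both $u$ and $g$. At all other points we set $g_1=\infty$.
\end{proof}

\section{Reilly's identity and the double obstacle problem}\label{sec:obst}

Let $U$ be a smooth bounded convex domain with outer normal $\nu$, and let $h\in C^\infty(\overline U)$ be convex. Let $V\in C^\infty(\overline U;\R^n)$ satisfy $V\cdot\nu=0$ on $\partial U$. Write $\nabla V=(\partial_jV^i)$ and $f=\vrho^{-1}\diver(\vrho V)=\diver V-\nabla h\cdot V$. Direct differentiation gives
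\begin{equation}\label{reilly}
\vrho^{-1}\diver(\vrho\,\nabla V\,V)=\tr\big[(\nabla V)^2\big]+\nabla^2h\,V\cdot V+V\cdot\nabla f .
\end{equation}
Differentiating $V\cdot\nu=0$ along $V$, and denoting by $\mathcal B$ the second fundamental form of $\partial U$, we also have
\begin{equation}\label{bdry}
\nabla V\,V\cdot\nu=-\mathcal B(V,V)\le0\qquad\text{on }\partial U .
\end{equation}
These are the identities behind \cite[Section 4]{ACP}. Here they serve as a maximum principle.

\begin{proposition}\label{prop:obst}
Let $\lambda>0$, and let $\psi_-\le\psi_+$ be Lipschitz functions on $\Omega$ with $\Phi(\nabla\psi_\pm)\le\lambda$ a.e. Then there is a Lipschitz function $v$ such that
\[
\psi_-\le v\le\psi_+,\qquad\Phi(\nabla v)\le\lambda\quad\text{a.e. in }\Omega,
\]
and
\begin{equation}\label{vmin}
\int_\Omega\Phi(\nabla v)\,d\m\le\int_\Omega\Phi(\nabla\vphi)\,d\m\quad\text{for all }\vphi\in\E(\Omega)\text{ with }\psi_-\le\vphi\le\psi_+ .
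\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1.} We regularize the problem on a smooth convex domain $U\Subset\Omega$. For large $j$ let $h_j=h*\eta_{1/j}$, $\vrho_j=e^{-h_j}$ and $\psi_\pm^j=\psi_\pm*\eta_{1/j}$. The function $M_j(\xi)=\inf_{\xi'}\{\Phi(\xi')+j|\xi-\xi'|^2\}$ satisfies $0\le M_j\le\Phi$ and $0\le\nabla^2M_j\le2j\,\mathrm{Id}$. Therefore
\[
\Phi_j(\xi)=(M_j*\eta_{j^{-2}})(\xi)+j^{-3}|\xi|^2
\]
is smooth, even and uniformly convex, with bounded Hessian. Moreover $\Phi_j\to\Phi$ locally uniformly, and
\begin{equation}\label{phij}
0\le\Phi_j(\xi)\le\Phi(\xi)+j^{-3}(1+|\xi|^2).
\end{equation}
Since $\{\Phi\le\lambda\}$ is convex, we have $\Phi_j(\nabla\psi^j_\pm)\le\lambda_j$, where $\lambda_j=\max_{\{\Phi\le\lambda\}}\Phi_j\to\lambda$.

Fix a smooth convex function $\beta$ on $\R$, with bounded second derivative, which vanishes exactly on $(-\infty,0]$. Let $v_j$ be the minimizer in $W^{1,2}(U)$ of
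\[
J_j(v)=\int_U\Big[\Phi_j(\nabla v)+j\beta(v-\psi^j_+)+j\beta(\psi^j_--v)+\frac1{2j}(v-\psi^j_+)^2\Big]\vrho_j\,dx .
\]
The field $V=\nabla\Phi_j(\nabla v_j)$ satisfies $\diver(\vrho_jV)=\vrho_jf$ in $U$ and $V\cdot\nu=0$ on $\partial U$, where
\[
f=j\beta'(v_j-\psi_+^j)-j\beta'(\psi_-^j-v_j)+\tfrac1j(v_j-\psi_+^j).
\]
Truncation shows that $v_j$ is bounded. This conormal problem is uniformly elliptic with smooth data, so $v_j\in C^\infty(\overline U)$ by \cite[Theorem 2]{Li1} and Schauder theory.

\emph{Step 2.} We claim that $w=\Phi_j(\nabla v_j)$ satisfies $w\le\lambda_j$ in $U$. We have
\[
\nabla f=b_+(\nabla v_j-\nabla\psi_+^j)+b_-(\nabla v_j-\nabla\psi_-^j),\qquad b_+\ge1/j,\quad b_-\ge0 .
\]
By the convexity of $\Phi_j$,
\[
V\cdot(\nabla v_j-\nabla\psi_\pm^j)\ge w-\Phi_j(\nabla\psi^j_\pm)\ge w-\lambda_j .
\]
Thus $V\cdot\nabla f\ge(w-\lambda_j)/j$ on $\{w>\lambda_j\}$. Since $\nabla V=\nabla^2\Phi_j\,\nabla^2v_j$ is the product of a positive definite matrix and a symmetric one, its eigenvalues are real and $\tr[(\nabla V)^2]\ge0$. Also, $\nabla V\,V=\nabla^2\Phi_j\,\nabla w$. We multiply \eqref{reilly}, written for $h_j$, by $(w-\lambda_j)_+\vrho_j$ and integrate by parts. Using \eqref{bdry} and the convexity of $h_j$, we find
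\[
\frac1j\int_U(w-\lambda_j)_+^2\,\vrho_j\,dx\le-\int_{\{w>\lambda_j\}}\nabla^2\Phi_j\,\nabla w\cdot\nabla w\;\vrho_j\,dx\le0 ,
\]
and the claim follows.

\emph{Step 3.} The convex sets $\{\Phi_j\le\lambda_j\}$ are uniformly bounded, so the functions $v_j$ are uniformly Lipschitz. Since $J_j(v_j)\le J_j(\psi^j_+)\le C$, the integrals of $\beta(v_j-\psi^j_+)$ and $\beta(\psi^j_--v_j)$ tend to zero. Hence a subsequence converges uniformly to a function $v_U$, with $\psi_-\le v_U\le\psi_+$ and $\Phi(\nabla v_U)\le\lambda$.

Let $\vphi$ be as in \eqref{vmin}, and let $\vphi_j=\vphi*\eta_{1/j}$. In $U$ we have $\psi_-^j\le\vphi_j\le\psi_+^j$, and $|\nabla\vphi_j|\le Cj$ because $\vphi$ is locally bounded. By Jensen's inequality, $\Phi(\nabla\vphi_j)\le\Phi(\nabla\vphi)*\eta_{1/j}$. Lower semicontinuity and \eqref{phij} now give
\[
\int_U\Phi(\nabla v_U)\,d\m\le\liminf_j J_j(v_j)\le\limsup_jJ_j(\vphi_j)\le\int_\Omega\Phi(\nabla\vphi)\,d\m .
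\]
Finally we let $U$ exhaust $\Omega$. A subsequence of the $v_U$ converges locally uniformly, and by lower semicontinuity its limit has the required properties.
\end{proof}

\section{Proof of Theorems \ref{thm:p}, \ref{thm:global} and \ref{thm:local}}\label{sec:proof}

The global and the local estimate follow from the same inequality. From now on $W=\Phi(\nabla u)$ and $W_M=\min\{W,M\}$.

\begin{proposition}\label{prop:main}
Let $s>1$, $u\in\E(\Omega)$ and $\Phi^*(F)\in L^1(\m)$, and let $\zeta:\Omega\to[0,1]$ be Lipschitz. Assume one of the following.
\begin{enumerate}
\item[(a)] $\zeta\equiv1$, and $u$ minimizes $\mathcal F(\,\cdot\,;\Omega)$ in $\E(\Omega)$. In this case set $\Theta=0$.
\item[(b)] $\Omega$ and $u$ are bounded, and $\mathcal F(u;\Omega)\le\mathcal F(u+\zeta\vphi;\Omega)$ for all bounded $\vphi\in\E(\Omega)$. In this case set $\Theta=\overline\Phi\big(\frac12\|\nabla\zeta\|_\infty\osc_\Omega u\big)$.
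\end{enumerate}
Let $D=\Phi^*(F)+\Theta$. Then, for every $M>0$,
\begin{equation}\label{main}
\int_{\{\zeta=1\}}W\,W_M^{s-1}\,d\m\le\frac12\int_\Omega W\,W_M^{s-1}\,d\m+C(p,q,s,\kappa)\int_\Omega D^s\,d\m .
\end{equation}
\end{proposition}

\begin{proof}
Constants denoted by $C$ depend only on $p,q,s,\kappa$, and further dependences are shown by subscripts. Fix $\lambda>0$ and $\e,\delta\in(0,1/2)$, and set
\[
Q(\lambda)=\int_\Omega\min\big\{W/\lambda,\,(W/\lambda)^{s+1}\big\}\,d\m<\infty .
\]

\emph{Step 1.} We construct the obstacles. Let
\[
X_1=T_\lambda^{-1}\nabla u\,\chi_{\{W>\lambda\}},\qquad X_2=T_\lambda^{-1}\nabla u\,\chi_{\{W\le\lambda\}},\qquad\gamma_1=p,\qquad\gamma_2=q(s+1).
\]
By \eqref{norm}, $\int_\Omega|X_i|^{\gamma_i}d\m\le CQ(\lambda)$ for $i=1,2$. In the variable $T_\lambda x$ the gradient of $u$ is $X_1+X_2$. Applying Lemma \ref{lem:lusin} in this variable, and then Chebyshev's inequality, we obtain a function $g$ such that
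\[
|u(x)-u(y)|\le|T_\lambda(x-y)|\big(\e g(x)+A_\e g(y)\big),\qquad
\m(\{g>t\})\le C(t^{-\gamma_1}+t^{-\gamma_2})\,Q(\lambda).
\]
Define $E=\{g>1/(2A_\e)\}$ and $S=\{g>1/(2\e)\}$. Then $S\subset E$, and
\begin{gather}
\m(E)\le C_\e\,Q(\lambda),\qquad\m(S)\le C\e^p\,Q(\lambda),\label{sizes}\\
|u(x)-u(y)|\le|T_\lambda(x-y)|\qquad\text{for }x\in\Omega\setminus S,\ y\in\Omega\setminus E .\label{lip}
\end{gather}
Suppose first that $E\ne\Omega$, and put
\[
\psi_+(x)=\inf_{y\in\Omega\setminus E}\big\{u(y)+|T_\lambda(x-y)|\big\},\qquad
\psi_-(x)=\sup_{y\in\Omega\setminus E}\big\{u(y)-|T_\lambda(x-y)|\big\}.
\]
In case (b) we truncate both functions at the levels $\inf u$ and $\sup u$. By \eqref{lip} they are finite, and
\begin{equation}\label{sandwich}
\psi_-\le\psi_+\ \text{ in }\Omega,\qquad\psi_-=u=\psi_+\ \text{ in }\Omega\setminus E,\qquad\psi_-\le u\le\psi_+\ \text{ in }\Omega\setminus S .
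\end{equation}
Moreover $\nabla\psi_\pm\in T_\lambda\overline B_1$ a.e., so $\Phi(\nabla\psi_\pm)\le\lambda$. Let $v$ be given by Proposition \ref{prop:obst}. If instead $E=\Omega$, let $v$ be a constant between $\inf u$ and $\sup u$.

\emph{Step 2.} We compare $u$ and $v$ with
\begin{equation}\label{z12}
z_1=u+\tfrac\zeta2(v-u),\qquad z_2=v+\tfrac\zeta2(u-v).
\end{equation}
These four functions coincide outside $E$, and so do their gradients almost everywhere. Since $\m(E)<\infty$, they all belong to $\E(\Omega)$. By the minimality of $u$,
\begin{equation}\label{comp1}
\int_EW\,d\m\le\int_E\big(\Phi(\nabla z_1)+F\cdot\nabla(u-z_1)\big)\,d\m .
\end{equation}
By \eqref{sandwich}, the function $\vphi=\min\{\max\{z_2,\psi_-\},\psi_+\}$ equals $z_2$ outside $S$. Almost everywhere on $\{\vphi\ne z_2\}$, its gradient is one of $\nabla\psi_\pm$. Hence \eqref{vmin} gives
\begin{equation}\label{comp2}
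\int_E\Phi(\nabla v)\,d\m\le\int_E\Phi(\nabla z_2)\,d\m+\lambda\,\m(S).
\end{equation}
This is trivially true also when $E=\Omega$.

Write $\nabla z_1=\xi_1+\omega$ and $\nabla z_2=\xi_2-\omega$, where
\[
\xi_1=(1-\tfrac\zeta2)\nabla u+\tfrac\zeta2\nabla v,\qquad\xi_2=\tfrac\zeta2\nabla u+(1-\tfrac\zeta2)\nabla v,\qquad\omega=\tfrac12(v-u)\nabla\zeta .
\]
Then $\Phi(\omega)\le\Theta$, and by convexity
\begin{equation}\label{conv}
\Phi(\xi_1)+\Phi(\xi_2)\le W+\Phi(\nabla v)-\mathcal D(\nabla u,\nabla v)\,\chi_{\{\zeta=1\}} .
\end{equation}
Also, $\Phi(\nabla(u-z_1))\le C(W+\lambda+\Theta)$. We add \eqref{comp1} and \eqref{comp2}, and use \eqref{young}, \eqref{conv} and \eqref{gap}. This yields
\begin{equation}\label{level0}
c_0\int_{\{\zeta=1,\,W>K\lambda\}}W\,d\m\le\lambda\,\m(S)+C\delta\int_E(W+\lambda)\,d\m+C_\delta\int_ED\,d\m .
\end{equation}
The last two terms are estimated by
\begin{gather*}
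\int_E(W+\lambda)\,d\m\le2\lambda\,\m(E)+\lambda\,Q(\lambda),\\
C_\delta\int_ED\,d\m\le\delta\lambda\,\m(E)+C_\delta\int_{\{C_\delta D>\delta\lambda\}}D\,d\m .
\end{gather*}
By \eqref{sizes}, the right-hand side of \eqref{level0} is therefore at most
\[
(C\e^p+C_\e\delta)\,\lambda\,Q(\lambda)+C_\delta\int_{\{C_\delta D>\delta\lambda\}}D\,d\m .
\]
Recall that $c_0$ and $K$ depend only on $p,q$. Choosing first $\e$ and then $\delta$, independently of $\lambda$, we arrive at
\begin{equation}\label{level}
\int_{\{\zeta=1,\,W>K\lambda\}}W\,d\m\le\frac{K^{1-s}}{2s}\,\lambda\,Q(\lambda)+C\int_{\{CD>\lambda\}}D\,d\m .
\end{equation}

\emph{Step 3.} We multiply \eqref{level} by $(s-1)\lambda^{s-2}$ and integrate over $(0,M)$. By Fubini's theorem the left-hand side becomes
\[
\int_{\{\zeta=1\}}W\min\{W/K,M\}^{s-1}\,d\m\ge K^{1-s}\int_{\{\zeta=1\}}W\,W_M^{s-1}\,d\m ,
\]
and the last term is at most $C\int_\Omega D^s\,d\m$. For the remaining term we note that
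\[
(s-1)\int_0^M\lambda^{s-1}\min\big\{W/\lambda,(W/\lambda)^{s+1}\big\}\,d\lambda\le s\,W\,W_M^{s-1}.
\]
Indeed, the left-hand side equals $WM^{s-1}$ if $W\ge M$, and it never exceeds $sW^s$. This proves \eqref{main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
For $s=1$, use $\mathcal F(u;\Omega)\le\mathcal F(0;\Omega)=0$ and \eqref{young}. For $s>1$, apply Proposition \ref{prop:main} in case (a). The first term on the right of \eqref{main} is finite and can be absorbed. We conclude by letting $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:p}]
Take $\Phi(\xi)=|\xi|^p/p$, so that $q=p$ and $\kappa=1$. By convexity, weak solutions are minimizers. Since $p\,\Phi(\nabla u)=|\A(\nabla u)|^{p'}$ and $p'\,\Phi^*(F)=|F|^{p'}$, the assertion is Theorem \ref{thm:global} with $s=\gamma/p'$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Poincar\'e inequality for log-concave weights \cite[Lemma 3.1]{ACP} gives
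\[
\Big|\int_\Omega f\vphi\,d\m\Big|\le C(\gamma)\,d_\Omega\,\|f\|_{L^\gamma(\m)}\|\nabla\vphi\|_{L^{\gamma'}(\m)}\qquad\text{for }\vphi\in W^{1,p}(\Omega;\vrho).
\]
By the Hahn--Banach theorem, $\int_\Omega f\vphi\,d\m=\int_\Omega F\cdot\nabla\vphi\,d\m$ for some $F$ with $\|F\|_{L^\gamma(\m)}\le C(\gamma)d_\Omega\|f\|_{L^\gamma(\m)}$. Then \eqref{weak} holds for $\vphi\in W^{1,p}(\Omega;\vrho)$, and by truncation whenever $\nabla\vphi\in L^p(\m)$. Now apply Theorem \ref{thm:p}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Let $r\le\sigma<\tau\le R$, and let $\zeta\in C_c^\infty(B_\tau)$ satisfy $0\le\zeta\le1$, $\zeta=1$ in $B_\sigma$ and $|\nabla\zeta|\le2/(\tau-\sigma)$. We apply Proposition \ref{prop:main}, case (b), on the convex set $\Omega_\tau$. By \eqref{pq}, the bounded function $Z(\sigma)=\int_{\Omega_\sigma}W\,W_M^{s-1}d\m$ satisfies
\[
Z(\sigma)\le\frac12Z(\tau)+C\int_{\Omega_R}\Phi^*(F)^s\,d\m+C\Big(\frac{R-r}{\tau-\sigma}\Big)^{qs}\m(\Omega_R)\,\overline\Phi\Big(\frac{\osc_{\Omega_R}u}{R-r}\Big)^s .
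\]
The iteration lemma \cite[Lemma 6.1]{Giu} removes the first term on the right. It remains to let $M\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:lip}}\label{sec:lip}

We repeat the comparison of Section \ref{sec:proof} along a bounded sequence of levels, in the manner of De Giorgi. Let $N=n+a$. For a convex open set $U\subset\Omega_R$ and $x\in U$, write $U(x,\rho)=U\cap B_\rho(x)$. By \eqref{mcp} and a change of variables,
\begin{equation}\label{contract}
\int_{G}\phi\big(x+t(z-x)\big)\,d\m(z)\le C\,t^{-N}\int_{x+t(G-x)}\phi\,d\m
\end{equation}
for all measurable $G\subset U$, $\phi\ge0$ and $0<t\le1$. In particular
\begin{equation}\label{doubling}
\m\big(U(x,t\rho)\big)\ge c\,t^N\,\m\big(U(x,\rho)\big).
\end{equation}
Fix radii $r<r_1<r_2<R$.

\medskip

\noindent\emph{Step 1.} We show that
\begin{equation}\label{alls}
W,\ |\nabla u|\in L^s(\Omega_{r_1};\m)\qquad\text{for every }s<\infty .
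\end{equation}
Integrate $|\nabla\vphi|$ along the segment $[x,z]$, use the symmetry in $x,z$ to keep only the half where $t\ge1/2$, and apply \eqref{contract}. This gives the Poincar\'e inequality
\[
\int_{\Omega_R}\int_{\Omega_R}|\vphi(x)-\vphi(z)|\,d\m(z)\,d\m(x)\le C\int_{\Omega_R}|\nabla\vphi|\,d\m .
\]
If $\Omega_R\setminus\overline B_{r_2}$ is nonempty, we change $f$ on this set by a constant, so as to obtain a function $\tilde f$ with zero mean. Otherwise constants are admissible variations, so that $\tilde f=f$ already has zero mean. By the Hahn--Banach theorem there is a bounded field $F$ with $\int_{\Omega_R}\tilde f\vphi\,d\m=\int_{\Omega_R}F\cdot\nabla\vphi\,d\m$ for all bounded $\vphi\in\E(\Omega_R)$. Thus $u$ is a local minimizer of $\mathcal F$ in $\Omega_{r_2}$, and \eqref{alls} follows from Theorem \ref{thm:local}. In particular $u$ is continuous in $\Omega_{r_1}$.

\medskip

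\noindent\emph{Step 2.} For $\Lambda\ge1$ to be chosen and $k=0,1,2,\dots$, set
\[
\lambda_k=(2-2^{-k})\Lambda,\qquad\tau_k=r+2^{-k}(r_1-r),\qquad Y_k=\m\big(\Omega_{\tau_k}\cap\{W>\lambda_k\}\big).
\]
We write $\mathsf P$ for any quantity of the form $C(2^k\Lambda)^C$. Here $C$ may depend on $u$ and on the data, and may change from line to line, but it does not depend on $k$ or $\Lambda$.

Fix $k$, and let $U=\Omega_{\tau_k}$ and $\lambda=(\lambda_k+\lambda_{k+1})/2$. Let $d$ and $d'$ be the support functions of $\{\Phi\le\lambda\}$ and $\{\Phi\le\lambda_k\}$ respectively; both are norms. By convexity and \eqref{pq},
\begin{equation}\label{philip}
|\Phi(\xi+\omega)-\Phi(\xi)|\le C(1+|\xi|+|\omega|)^{q-1}|\omega| .
\end{equation}
Hence there is a number $b$ with $1\le b\le\mathsf P$ such that
\begin{equation}\label{dd}
d'(y)+|y|/b\le d(y)\le b\,|y|\qquad\text{for all }y\in\R^n .
\end{equation}
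Put $\phi=|\nabla u|\chi_{\{W>\lambda_k\}}$ and $I=\int_U\phi^{2N}d\m$. We claim that, for $x,y\in U$ and $\ell=|x-y|>0$,
\begin{equation}\label{morrey}
|u(x)-u(y)|\le d(x-y)-\frac{\ell}{2b}+\mathsf P\,\ell\,\Big(\frac1{\m(U(x,2\ell))}\int_{U(x,2\ell)}\phi^{2N}\,d\m\Big)^{\frac1{2N}} .
\end{equation}
To prove it, let $G=U\big(\frac{x+y}2,\frac{\ell}{4b^2}\big)$. For $z\in G$, \eqref{dd} gives
\[
d'(x-z)+d'(z-y)\le d'(x-y)+\frac\ell{2b}\le d(x-y)-\frac\ell{2b}.
\]
Moreover $|\nabla u\cdot\omega|\le d'(\omega)+\phi\,|\omega|$ for every vector $\omega$. Integrating along the segments $[x,z]$ and $[y,z]$, we get for a.e. $z\in G$
\[
|u(x)-u(y)|\le d(x-y)-\frac\ell{2b}+\ell\int_0^1\big[\phi(x+t(z-x))+\phi(y+t(z-y))\big]\,dt .
\]
These segments lie in $U(x,2\ell)$, and $\m(U(x,2\ell))\le\mathsf P\,\m(G)$ by \eqref{doubling}. We average over $z\in G$ and use H\"older's inequality and \eqref{contract}. Since $\int_0^1t^{-1/2}dt<\infty$, we obtain \eqref{morrey}.

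Now define the Lipschitz envelopes
\[
\psi_-(x)=\inf_{y\in U}\{u(y)+d(x-y)\},\qquad\psi_+(x)=\sup_{y\in U}\{u(y)-d(x-y)\} .
\]
They satisfy $\inf_U u\le\psi_-\le u\le\psi_+\le\sup_U u$ and $\Phi(\nabla\psi_\pm)\le\lambda$ in $U$. Let $E=U\cap\{\psi_-<\psi_+\}$. If $x\in E$, then $|u(x)-u(y)|>d(x-y)$ for some $y\in U$. For each such $y$, \eqref{morrey} gives
\begin{equation}\label{stop}
\m\big(U(x,2\ell)\big)\le\mathsf P\int_{U(x,2\ell)}\phi^{2N}\,d\m .
\end{equation}
By Vitali's covering lemma and \eqref{doubling}, it follows that $\m(E)\le\mathsf P I$. Furthermore $\m(U(x,2\ell))\ge c\,\ell^N$ by \eqref{doubling}. So \eqref{stop} forces $\ell\le\mathsf PI^{1/N}$, and then by \eqref{morrey}
\[
|u(x)-u(y)|-d(x-y)\le\mathsf P\,\ell^{1/2}I^{1/(2N)}\le\mathsf PI^{1/N}.
\]
We have shown that
\begin{equation}\label{gain}
\m(E)\le\mathsf P\,I,\qquad\psi_+-\psi_-\le\mathsf P\,I^{1/N}\quad\text{in }U.
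\end{equation}

\medskip

\noindent\emph{Step 3.} Let $v$ be given by Proposition \ref{prop:obst} on $U$. Take $\zeta\in C^\infty_c(B_{\tau_k})$ with $0\le\zeta\le1$, $\zeta=1$ in $B_{\tau_{k+1}}$ and $|\nabla\zeta|\le\mathsf P$, and define $z_1,z_2$ by \eqref{z12}. This time $z_2$ lies between the obstacles everywhere. The minimality of $u$ and $v$ gives
\[
\int_E\big(W+\Phi(\nabla v)\big)\,d\m\le\int_E\big(\Phi(\nabla z_1)+\Phi(\nabla z_2)+|f|\,|u-v|\big)\,d\m .
\]
We use \eqref{conv}, \eqref{philip} and \eqref{gain}, together with $|\nabla v|\le b$ and $|u-v|\le\osc_U u$, to deduce
\begin{equation}\label{cacc}
\int_{\Omega_{\tau_{k+1}}}\mathcal D(\nabla u,\nabla v)\,d\m\le\mathsf P\,I^{1/N}\int_E(1+|\nabla u|)^{q-1}\,d\m .
\end{equation}

Since $\Phi^{1/p}$ is convex,
\[
\mathcal D(\nabla u,\nabla v)\ge t_1^p+t_2^p-2\Big(\frac{t_1+t_2}2\Big)^p,\qquad t_1=W^{1/p},\quad t_2=\Phi(\nabla v)^{1/p}.
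\]
For $t_1>t_2$ the right-hand side increases with $t_1$ and decreases with $t_2$. On $\{W>\lambda_{k+1}\}$ it is therefore at least its value at $t_1=\lambda_{k+1}^{1/p}$, $t_2=\lambda^{1/p}$, which is at least $c\,4^{-k}\Lambda$. So the left-hand side of \eqref{cacc} is at least $c\,4^{-k}Y_{k+1}$.

Fix $\theta>0$ so small that $(1-\theta)(1-\theta+1/N)=1+\mu$ with $\mu>0$. By \eqref{alls} and H\"older's inequality,
\[
I\le C\,Y_k^{1-\theta},\qquad\int_E(1+|\nabla u|)^{q-1}\,d\m\le C\,\m(E)^{1-\theta}.
\]
Inserting these bounds and \eqref{gain} in \eqref{cacc}, we conclude that
\[
Y_{k+1}\le C\,(2^k\Lambda)^C\,Y_k^{1+\mu}\qquad\text{for all }k\ge0 .
\]
By \cite[Lemma 7.1]{Giu}, $Y_k\to0$ provided that $Y_0\le c\,\Lambda^{-C/\mu}$, where $c>0$ is independent of $\Lambda$. By \eqref{alls} we have $Y_0\le C_s\Lambda^{-s}$ for every $s$, so this condition holds when $\Lambda$ is large. Then $W\le2\Lambda$ a.e. in the convex set $\Omega_r$, and the theorem follows.\qed

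\section{Some remarks on the assumptions}\label{sec:rem}

Log-concavity cannot be replaced by a Muckenhoupt condition. Let $n\ge2$ and $\vrho=|x|^a$ with $0<a<n$, which is an $A_2$ weight. Let $\beta\in(0,1)$ solve $\beta(\beta+n-2+a)=n-1$. Then $u=|x|^{\beta-1}x_1$ is a bounded weak solution to $\diver(\vrho\nabla u)=0$ in $B_1$, and $\nabla u\notin L^\gamma(\m)$ near the origin for large $\gamma$. Convexity of $\Omega$ cannot be dropped either, as shown by the harmonic function $r^{\pi/\omega}\cos(\pi\vartheta/\omega)$ in a plane sector of opening $\omega>\pi$.

The Neumann condition is essential. The function $u=x_n^{1-a}$, $0<a<1$, considered in \cite{ACP}, vanishes on $\{x_n=0\}$ and solves $\diver(x_n^a\nabla u)=0$. However $|\nabla u|^\gamma x_n^a$ is not integrable up to the boundary when $\gamma\ge1+1/a$.

The boundedness of $u$ cannot be omitted in Theorems \ref{thm:local} and \ref{thm:lip}. By the examples of Giaquinta and Marcellini \cite{Gia,Ma}, the integrand $\xi_1^2+\dots+\xi_{n-1}^2+\xi_n^4$ has unbounded local minimizers when $n\ge6$. Theorem \ref{thm:global} needs no such assumption.

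Finally, the convexity of $\Phi^{1/p}$ was used only in Step 3 of Section \ref{sec:lip}. We do not know whether Theorem \ref{thm:lip} holds without it. Our arguments are scalar, and they give no information on systems.

\end{document}
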